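\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
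\newcommand{\Hinv}{\cH_{\mathrm{inv}}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\begin{document}

\title{On local decay and return to equilibrium for interacting quantum fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove return to equilibrium for the $\cP(\vp)_2$ quantum field theory in infinite volume, at every coupling and every positive temperature. Apart from the simple eigenvalue $0$, the spectrum of the Liouvillean is absolutely continuous, and for a dense algebra of observables the correlations are $O(t^{-1/2}\log t)$. The spectral result extends to all relativistic theories with a stress-energy tensor in one space dimension. In two space dimensions we exclude non-trivial eigenvectors.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the large-time behaviour of a quantum field which interacts with itself everywhere in space. We show that, at positive temperature, a local disturbance of such a field disperses and the field relaxes to its equilibrium state. There is no cut-off in the interaction, and neither the coupling nor the temperature is restricted.

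\medskip

\noindent\textbf{Model.} We consider the scalar field on the line with the formal Hamiltonian
\begin{equation}\label{H}
H=\int_\R\Big(\tfrac12\wick{\pi^2+(\p_x\vp)^2+m^2\vp^2}+\wick{\cP(\vp)}\Big)dx ,
\end{equation}
where $m>0$ and $\cP$ is any real polynomial bounded from below. It defines a dynamics on the algebra of local observables \cite{GJ1}. For each inverse temperature $\beta\in(0,\infty)$, H{\o}egh-Krohn \cite{HK} constructed a translation invariant equilibrium (KMS) state $\om$ for this dynamics; see also \cite{GeJ,JR} and the Supplement.

Let $\cH$ be the Hilbert space of the representation defined by $\om$, let $\Om\in\cH$ represent $\om$, and let $\cM$ be the von Neumann algebra of the observables. The vector $\Om$ is cyclic and separating for $\cM$. Space-time translations act by
\begin{equation}\label{LP}
\al_{t,x}(A)=e^{i(tL-xP)}Ae^{-i(tL-xP)},\qquad L\Om=P\Om=0 .
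\end{equation}
The operator $L$ is called the Liouvillean. We write $\al_t:=\al_{t,0}$.

Let $\phi(u)$ be the field smeared with a space-time test function $u$. Decay rates will be stated for the unital $*$-algebra $\fG$ generated by the $\phi(u)$ with
\begin{equation}\label{gauss}
u(t,x)=q(t)e^{-(t-z)^2}g(x),\qquad q\ \text{a polynomial},\quad z\in\C,\quad g\in C_0^\infty .
\end{equation}
The subspace $\fG\Om$ is dense in $\cH$.

\medskip

\noindent\textbf{Problem.} The initial states are the normal states $\om'$, that is, those given by density matrices on $\cH$. They include all states obtained from $\om$ by operations in a bounded region of space-time. Relaxation is described by the following properties.
\begin{itemize}
\item \textit{Return to equilibrium}: $\om'(\al_t(A))\to\om(A)$ as $t\to\pm\infty$, for all normal $\om'$ and all $A\in\cM$.
\item \textit{Absolute continuity} of the spectrum of $L$ on $\Om^\perp$. This implies return to equilibrium.
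\item \textit{Local decay with a rate}, in regions which expand with time. This bounds from below the speed at which a disturbance leaves.
\end{itemize}

Such properties have been studied extensively for a small system coupled to a \textit{free} field. At zero temperature, Faupin and Sigal \cite{FS1,FS2} obtained minimal photon velocity bounds, and deduced asymptotic completeness of Rayleigh scattering from a bound on the photon number; see \cite{DGK} for the spin-boson model. At positive temperature, return to equilibrium was proved in \cite{JP,BFS}, and for local perturbations of ideal gases in \cite{Rob,BM}. The scattering theory of \eqref{H} with a space cut-off in the interaction is developed in \cite{DG}. In all these works the quanta move freely once they leave a bounded region, and this is the source of relaxation.

For \eqref{H} at positive temperature this mechanism is absent, since an excitation keeps colliding with the thermal background wherever it goes. Decay of time correlations in such systems has been a standing hypothesis of quantum statistical mechanics, see e.g. \cite{Rob,HKT}. To our knowledge it has not been proved for any translation invariant quantum Hamiltonian at $0<\beta<\infty$, except for models with explicit dynamics, such as quasi-free or conformal ones.

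The closest results are the following. Narnhofer and Thirring \cite{NT} used Galilei invariance to prove mixing for interacting fermions in the tracial state, that is, at infinite temperature. J\"akel, Narnhofer and Wreszinski \cite{JNW} considered a class of relativistic theories containing \eqref{H}. They obtained weak asymptotic abelianness in certain invariant states arbitrarily close to $\om$, which leaves open the case of $\om$ itself. Ampelogiannis and Doyon \cite{AD} proved ergodicity of spin systems along almost every space-time ray, without control of any given ray. In formal perturbation theory, return to equilibrium is lost when the space cut-off is removed \cite{DFP}.

\medskip

\noindent\textbf{Results.} In the first two theorems $\cP$, $m$ and $\beta$ are arbitrary, as above.

\begin{theorem}[Return to equilibrium]\label{thm:rte}
Let $|v|<1$. The operator $L-vP$, and in particular $L$, has purely absolutely continuous spectrum on $\Om^\perp$. For every normal state $\om'$ and every $A\in\cM$,
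\begin{equation}\label{rte}
\lim_{t\to\pm\infty}\om'(\al_{t,vt}(A))=\om(A).
\end{equation}
\end{theorem}

\begin{theorem}[Local decay]\label{thm:ld}
For $A,B\in\fG$ there is $C<\infty$ such that, for $|t|\ge2$ and $|x|\le|t|$,
\begin{equation}\label{ld}
\big|\om(B\,\al_{t,x}(A))-\om(B)\om(A)\big|\le C\,\frac{|t|^{1/2}+|x|}{|t|}\,\log|t| .
\end{equation}
\end{theorem}

The mechanism behind these results does not depend on the model. The terms used in the next theorem are made precise in Definitions \ref{def:state} and \ref{def:T}. We denote by $\Hinv$ the space of vectors invariant under all space-time translations. It equals $\C\Om$ if the state clusters in space.

\begin{theorem}[General theories]\label{thm:gen}
Let $\om$ be a thermal state of a relativistic field theory with a stress-energy tensor in $d$ space dimensions, and let $v\in\R^d$, $|v|<1$.
\begin{itemize}
\item[(a)] If $d=1$, the spectrum of $L-vP$ on $\Hinv^\perp$ is purely absolutely continuous.
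\item[(b)] If $d=2$, the operator $L-v\cdot P$ has no eigenvectors in $\Hinv^\perp$.
\end{itemize}
\end{theorem}

\noindent\textbf{Remarks.}

1) At fixed $x$, the power $|t|^{-1/2}$ in \eqref{ld} cannot be improved for the class of models considered. For $\cP=0$ and $A=B=\phi(u)$ with generic real $u$, stationary phase shows that the left side is exactly of this order. We do not know whether the logarithm is needed.

2) By the KMS condition, \eqref{ld} also bounds $|\om'(\al_{t,x}(A))-\om(A)|$ for the states $\om'=\om(B^*\cdot B)$, where $B\in\fG$ and $\om(B^*B)=1$. The integral of this deviation over $|x|\le|t|^\gamma$ therefore tends to zero for every $\gamma<1/2$. In this sense a disturbance escapes at least diffusively. This is a positive temperature counterpart of the minimal velocity bounds of \cite{FS1}.

3) By Theorem \ref{thm:rte}, $\om$ is the only stationary normal state, and the only constants of motion in $\cM$ are the multiples of the identity. It follows that $\cM$ is a factor of type III$_1$ and that the spectrum of $L$ is $\R$ (see \cite{Lo}).

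4) Locality, the KMS condition and spatial clustering alone do not imply Theorem \ref{thm:gen}. Add to the free thermal field an independent, static, stationary Gaussian random function of $x$ with a smooth, compactly supported covariance. The three properties persist, while the kernel of $L$ becomes infinite dimensional.

5) Our method gives nothing for $d\ge3$, and we have not verified the hypotheses of part (b) for the $\vp^4_3$ model. We also make no claim about initial states which differ from $\om$ throughout space.

\medskip

\noindent\textbf{Approach and organization of the paper.} We follow the scheme of propagation observables as it is set up in \cite{FS1}. One takes an observable with a simple Heisenberg derivative, cuts it off outside the light cone, and controls the remainder by an a priori bound which grows more slowly than $t$. In \cite{FS1} the observables are second quantized one-photon operators, and the a priori bound concerns the photon number. Neither is available here. Our observable is the generator of Lorentz boosts, whose Heisenberg derivative is the momentum.

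A boost with small velocity $V$ displaces an event at time $t$ by $Vt$, and hardly moves an event at time $0$. A thermal state is not boost invariant \cite{Oj}. However, the mean velocity of the matter in a ball of radius $t$ has thermal fluctuations of order $t^{-d/2}$, so a smaller boost cannot be detected in that ball. For $d=1$ we can thus displace the later event by almost $t^{1/2}$ at no cost. This converts decay of correlations in space into decay in time.

The use of boosts in spectral theory is known for invariant states, namely the vacuum \cite{Ma,Kr} and the trace \cite{NT}. To quantify the lack of invariance we use Bogoliubov's inequality \cite{GW}, as in the Mermin--Wagner theorem \cite{MW}. Fluctuations of conserved quantities inside a light cone also underlie the lower bounds on diffusion constants in \cite{Pr,Do}.

The a priori bound is introduced in Section \ref{sec:boost}. Sections \ref{sec:first} and \ref{sec:second} derive two propagation estimates from it, the first of which gives Theorem \ref{thm:gen}. In Section \ref{sec:model} we establish the bound for the model \eqref{H} and prove Theorems \ref{thm:rte} and \ref{thm:ld}. Appendices \ref{sec:comm} and \ref{sec:eucl} contain commutator computations and Euclidean estimates. The Supplement states the known facts about the model which we use.

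\medskip

\noindent\textbf{Notations.} We write $a\lesssim b$ if $a\le Cb$, where $C$ may depend on the theory, on $\beta$, and on fixed observables and cut-off functions. It never depends on times, length scales, volumes or averaging measures. We set $\lan t\ran:=(1+t^2)^{1/2}$ and $O_R:=\{(t,x):|t|+|x|\le R\}$. The total variation of a measure $\nu$ is $\|\nu\|_1$.

\section{The boost as a propagation observable}\label{sec:boost}

In Sections \ref{sec:boost}--\ref{sec:second} we consider a finite multiplet $\phi$ of hermitian Bose fields on $\R^{1+d}$. Let $\fB$ be its Borchers algebra, that is, the unital $*$-algebra of polynomials in $\phi$ with Schwartz kernels. An element is \textit{supported in $O_R$} if its kernels vanish whenever one of their arguments lies outside $O_R$.

Translations act on $\fB$ by $\al_a\phi(z)=\phi(z+a)$, with generators $\p_0,\p_1,\dots,\p_d$. The infinitesimal boosts are the derivations given by $\delta_j\phi=(t\p_j+x_j\p_0+M_j)\phi$. Here the $M_j$ are constant real matrices, which vanish for a scalar field. Thus
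\begin{equation}\label{poincare}
\delta_j\,\al_{t,x}=\al_{t,x}\,(\delta_j+t\p_j+x_j\p_0).
\end{equation}
For $d=1$ we write $\delta$ for $\delta_1$.

The dense subalgebra $\fG\subset\fB$ is defined by \eqref{gauss}. It is invariant under $\delta_j$, $\p_\mu$ and $\al_{t,x}$, also for complex $t$. For $A\in\fG$ and a compactly supported complex measure $\nu$ on $\R^{1+d}$, let
\[
A[\nu]:=\int\al_a(A)\,d\nu(a).
\]
We denote by $\fG'$ the $*$-algebra generated by these averages.

\begin{definition}\label{def:state}
A \textit{thermal state} is a continuous, positive, normalized and translation invariant functional $\om$ on $\fB$ such that, in the representation defined by $\om$, the fields commute at space-like separation, and
\begin{equation}\label{kms}
\om(BA)=\om(A\,\al_{i\beta}(B)),\qquad A\in\fB,\ B\in\fG .
\end{equation}
\end{definition}

By integration, \eqref{kms} also holds for $B\in\fG'$. On the Hilbert space $\cH=\overline{\fB\Om}$ we define $L$ and $P$ by $\al_{t,x}(A)\Om=e^{i(tL-x\cdot P)}A\Om$. We use the seminorm
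\[
\|X\|_\#^2:=\|X\Om\|^2+\|X^*\Om\|^2 .
\]
The a priori bound mentioned in the Introduction is the following.

\begin{definition}\label{def:bb}
A thermal state satisfies the \textit{boost bound} if there is $C<\infty$ such that
\begin{equation}\label{bb}
|\om(\delta_jX)|\le CR^{d/2}\|X\|_\#
\end{equation}
for all $j$, all $R\ge1$ and all $X\in\fB$ supported in $O_R$.
\end{definition}

We will apply \eqref{bb} to products of observables at distant times, so we need bounds on such products which are uniform in time. For $Z\in\fG'$ set $\widetilde Z:=Z\al_{i\beta}(Z^*)$ and
\[
\|Z\|_*^2:=\max\big\{\|Z^*Z\Om\|,\ \|ZZ^*\Om\|,\ \|\widetilde Z\Om\|,\ \|\widetilde{Z^*}\Om\|\big\}.
\]
This quantity does not change when $Z$ is translated.

\begin{lemma}\label{lem:prod}
For $Y,Z\in\fG'$ and $A,B\in\fG$,
\begin{align}
\|YZ\|_\#&\le\sqrt2\,\|Y\|_*\|Z\|_*,\label{prod1}\\
\|B\,A[\nu]\|_\#^2&\lesssim\|\nu\|_1\,\|A[\nu]\|_\# .\label{prod2}
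\end{align}
\end{lemma}

\begin{proof}
By \eqref{kms}, $\|YZ\Om\|^2=\om(Y^*Y\widetilde Z)$. Applying the Cauchy--Schwarz inequality in two ways, we get
\begin{equation}\label{cs}
\|YZ\Om\|^2\le\|Y^*Y\Om\|\,\|\widetilde Z\Om\|,\qquad
\|YZ\Om\|^2\le\|Y\Om\|\,\|Y\widetilde Z\Om\| .
\end{equation}
The first inequality, used for $YZ$ and for $Z^*Y^*$, gives \eqref{prod1}.

Now let $Y=A[\nu]$. We have $\|BY\Om\|^2\le\|Y\Om\|\,\|B^*BY\Om\|$, and the second inequality in \eqref{cs} gives $\|Y^*B^*\Om\|^2\le\|Y^*\Om\|\,\|Y^*\widetilde{B^*}\Om\|$. In both cases the last factor is $\lesssim\|\nu\|_1$, by \eqref{prod1} applied under the integral sign. This proves \eqref{prod2}.
\end{proof}

\begin{lemma}\label{lem:ext}
Assume the boost bound, and fix $A,B\in\fG$. If $\nu,\nu'$ are supported in $O_R$, $R\ge1$, and $X=B[\nu']A[\nu]$, then
\begin{equation}\label{ext}
|\om(\delta_jX)|\lesssim R^{d/2}\|X\|_\#+\|\nu\|_1\|\nu'\|_1 .
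\end{equation}
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty(O_1)$ be equal to $1$ near the origin. Multiply all test functions in $A$ and $B$ by $\chi(\cdot/R)$. This turns $X$ into an element $X'$ supported in $O_{2R}$. The test functions change by $O(R^{-\infty})$ in every Schwartz seminorm, and a translation by a vector in $O_R$ costs only a power of $R$ in these seminorms. By the continuity of $\om$, both $\om(\delta_j(X-X'))$ and $\|X-X'\|_\#$ are $O(R^{-\infty})\|\nu\|_1\|\nu'\|_1$. It remains to apply \eqref{bb} to $X'$.
\end{proof}

Next we show that the boost bound holds whenever the boosts are generated by an energy density. The following definition lists the usual properties of a stress-energy tensor that we need.

\begin{definition}\label{def:T}
The theory \textit{has a stress-energy tensor} if its fields include $T^{00},\dots,T^{0d}$ with the following properties in the representation defined by $\om$.
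\begin{itemize}
\item[(i)] $\p_0T^{00}+\sum_j\p_jT^{0j}=0$.
\item[(ii)] There is a real, even $h\in C_0^\infty((-1,1))$ with $\int h=1$ such that
\[
i[T^{00}(h\otimes F),X]=a\,\p_0X+\sum_jb_j\,\delta_jX
\]
whenever $X$ is supported in $O_R$ and $F\in C_0^\infty(\R^d)$ equals $a+b\cdot x$ for $|x|\le R+2$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:T}
A thermal state of a theory with a stress-energy tensor satisfies the boost bound.
\end{proposition}

\begin{proof}
We first recall Bogoliubov's inequality. By \eqref{kms}, $\|X^*\Om\|=\|e^{-\beta L/2}X\Om\|$ for $X\in\fG$. Since $e^{-\beta L/2}$ is closed, this extends to $X\in\fB$. Let $E$ be the spectral measure of $L$, and let $K=K^*\in\fB$. By polarization,
\[
\om([K,X])=\int(1-e^{-\beta\lambda})\,d\lan K\Om,E(\lambda)X\Om\ran,\qquad
\|X\|_\#^2=\int(1+e^{-\beta\lambda})\,d\|E(\lambda)X\Om\|^2 .
\]
In particular, $\om(i[\p_0K,K])=\int\lambda(1-e^{-\beta\lambda})\,d\|E(\lambda)K\Om\|^2$. For real $y$ we have
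\begin{equation}\label{tanh}
\frac{(1-e^{-y})^2}{1+e^{-y}}=(1-e^{-y})\tanh\frac y2\le\frac y2(1-e^{-y}).
\end{equation}
Hence the Cauchy--Schwarz inequality gives
\begin{equation}\label{bog}
|\om([K,X])|^2\le\frac\beta2\,\om(i[\p_0K,K])\,\|X\|_\#^2 .
\end{equation}

Take $K=T^{00}(h\otimes F)$ with $F(x)=x_j\chi(x/R)$, where $\chi\in C_0^\infty(\R^d)$ is real and equals $1$ for $|x|\le3$. By (ii), $i[K,X]=\delta_jX$ for $X$ supported in $O_R$. By (i), $\p_0K=\sum_lT^{0l}(h\otimes\p_lF)$. Translation invariance and locality imply that, for real $f,G\in C_0^\infty(\R^d)$,
\[
\om\big(i[T^{0l}(h\otimes f),T^{00}(h\otimes G)]\big)=\int\overline{\hat f(k)}\,\hat G(k)\,c_l(k)\,dk ,
\]
where $c_l$ is the Fourier transform of a compactly supported distribution.

If $G=1$ on a large ball, the left side vanishes, by (ii) and the time invariance of $\om$. Thus $c_l(0)=0$, and so $|c_l(k)|\lesssim|k|\lan k\ran^{2s}$ for some integer $s$. Therefore
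\[
\om(i[\p_0K,K])\lesssim\|\nabla F\|_{H^s}^2\lesssim R^d ,
\]
and \eqref{bb} follows from \eqref{bog}.
\end{proof}

\section{The first propagation estimate}\label{sec:first}

In view of Proposition \ref{prop:T}, Theorem \ref{thm:gen} is a consequence of the following result.

\begin{theorem}\label{thm:spec}
Statements (a) and (b) of Theorem \ref{thm:gen} hold for every thermal state which satisfies the boost bound.
\end{theorem}

Fix $v$ with $|v|<1$, and set
\[
\tau_t:=\al_{t,vt},\qquad D_j:=\p_j+v_j\p_0,\qquad L_v:=L-v\cdot P .
\]
Then $\tau_t(A)\Om=e^{itL_v}A\Om$ and $(D_jA)\Om=i(v_jL-P_j)A\Om$. For a compactly supported measure $g$ on $\R$ we write $A[g]:=\int\tau_t(A)\,dg(t)$. An integrable function is identified with the measure of which it is the density.

\begin{proposition}\label{prop:first}
Assume the boost bound and let $A,B\in\fG$. For all $T\ge1$ and all $g$ supported in $[-2T,2T]$,
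\begin{equation}\label{first}
\Big|\int t\,\om(B\,\tau_t(D_jA))\,dg(t)\Big|\lesssim T^{d/2}\,\|g\|_1^{1/2}\,\|A[g]\|_\#^{1/2}+\|g\|_1 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{poincare}, $\delta_j\tau_t=\tau_t(\delta_j+tD_j)$. Since $\delta_j$ is a derivation, the integral in \eqref{first} equals
\[
\om\big(\delta_j(B\,A[g])\big)-\om\big((\delta_jB)\,A[g]\big)-\om\big(B\,(\delta_jA)[g]\big).
\]
The last two terms are $\lesssim\|g\|_1$ by the Cauchy--Schwarz inequality. The first is estimated by \eqref{ext} and \eqref{prod2}.
\end{proof}

\begin{lemma}\label{lem:inv}
If $\psi\in\cH$ is invariant under the groups $e^{is(v_jL-P_j)}$, $j=1,\dots,d$, then $\psi\in\Hinv$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto the kernel of $v_1L-P_1$. The vector $e=(v_1,1,0,\dots,0)$ is space-like. Hence $\om([B,\al_{se}(A)])\to0$ as $s\to\infty$, for $A,B\in\fG$. This follows from locality, after truncating the test functions as in the proof of Lemma \ref{lem:ext}. On the other hand, \eqref{kms} gives
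\[
\om([B,\al_{se}(A)])=\lan B^*\Om,e^{is(v_1L-P_1)}(1-e^{-\beta L})A\Om\ran .
\]
Averaging over $s$, we find that $\Pi(1-e^{-\beta L})A\Om=0$.

Thus $(1-e^{-\beta L})\psi'=0$ for every $\psi'$ in the range of $\Pi$ with bounded spectral support for $L$. Such vectors are dense in that range, so $L\Pi=0$. It follows that $L\psi=0$, and then $P_j\psi=0$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
(a) Let $d=1$ and $D:=D_1$. Taking for $g$ a Dirac measure in \eqref{first}, we obtain
\begin{equation}\label{half}
|\om(B\,\tau_t(DA))|\lesssim\lan t\ran^{-1/2},\qquad A,B\in\fG .
\end{equation}
This just fails to be square integrable. We improve it by inserting it back into \eqref{first}.

Let $A=DA_0$ with $A_0\in\fG$, so that $A^*=DA_0^*$. Let $g\in L^2([T,2T])$. By \eqref{half},
\[
\|A[g]\|_\#^2\lesssim\iint|g(t)|\,|g(s)|\,\lan t-s\ran^{-1/2}\,dt\,ds\lesssim T^{1/2}\|g\|_2^2 .
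\]
Set $\Psi:=(D^2A_0)\Om$ and $c(t):=\lan\Psi,e^{itL_v}\Psi\ran$. We use \eqref{first} with $B=(DA)^*$, together with $\|g\|_1\le T^{1/2}\|g\|_2$. This gives
\[
\Big|\int_T^{2T}t\,c(t)g(t)\,dt\Big|\lesssim T^{\frac12+\frac14+\frac18}\,\|g\|_2 .
\]
By duality, $\|c\|_{L^2([T,2T])}\lesssim T^{-1/8}$. Summing over $T=2^n$ and using $c(-t)=\overline{c(t)}$, we conclude that $c\in L^2(\R)$. Hence the spectral measure of $\Psi$ for $L_v$ is absolutely continuous.

Suppose that $\psi$ is orthogonal to all these vectors $\Psi$. For each $A_0\in\fG$, the bounded function $s\mapsto\lan\psi,e^{is(vL-P)}A_0\Om\ran$ then has vanishing second derivative, so it is constant. By Lemma \ref{lem:inv}, $\psi\in\Hinv$. Thus the absolutely continuous subspace of $L_v$ contains $\Hinv^\perp$.

\smallskip

(b) Let $d=2$ and $\lambda\in\R$. Denote by $E_\lambda$ the projection onto the kernel of $L_v-\lambda$, and put $g_T(t):=T^{-1}e^{-i\lambda t}\mathbf 1_{[T,2T]}(t)$. Let $A,B\in\fG$. By the spectral theorem, as $T\to\infty$,
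\[
A[g_T]\Om\to E_\lambda A\Om,\qquad A[g_T]^*\Om\to E_{-\lambda}A^*\Om ,
\]
and
\[
\frac1T\int t\,\om(B\,\tau_t(D_jA))\,g_T(t)\,dt\to\frac32\,\lan B^*\Om,E_\lambda(D_jA)\Om\ran .
\]
Given $\varepsilon>0$, choose $T_0\ge1$ such that $\|A[g_T-g_{T_0}]\|_\#\le\varepsilon^2$ for $T\ge T_0$. Apply \eqref{first} to $g=g_T-g_{T_0}$, divide by $T$ and let $T\to\infty$. We obtain $|\lan B^*\Om,E_\lambda(D_jA)\Om\ran|\lesssim\varepsilon$.

Hence $E_\lambda(D_jA)\Om=0$ for all $A\in\fG$ and all $j$. So the vectors in the range of $E_\lambda$ are invariant under the groups $e^{is(v_jL-P_j)}$, and Lemma \ref{lem:inv} completes the proof.
\end{proof}

\section{The second propagation estimate}\label{sec:second}

The estimate \eqref{half} applies only to observables which are derivatives. To treat general ones we decompose them according to length scales, and use clustering in space for the longest scale. Let $d=1$. We say that $\om$ is \textit{clustering} if, for all $A_1,\dots,A_k\in\fG$ and $2\le k\le4$, the truncated function
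\[
\om^T\big(\al_{0,y_1}(A_1),\dots,\al_{0,y_{k-1}}(A_{k-1}),A_k\big)
\]
is integrable over $\R^{k-1}$.

\begin{theorem}\label{thm:rate}
Let $d=1$. A clustering thermal state which satisfies the boost bound obeys \eqref{ld}.
\end{theorem}

\begin{proof}
We may assume that $\om(A)=\om(B)=0$. For a bounded function $h$ of compact support and $r\ge1$, we write
\[
h_r(y):=r^{-1}h(y/r),\qquad A(h):=\int h(y)\,\al_{0,y}(A)\,dy .
\]

The quantity $\|A(h_r)\|_*^4$ is given by four-point functions of averages of $A$, $A^*$ and their translates in imaginary time. All of these have zero expectation. Expanding in truncated functions and using clustering, we find $\|A(h_r)\|_*^4\lesssim\|h_r\|_2^4+\|h_r\|_4^4$. The same holds for $\p_0A$, so
\begin{equation}\label{av1}
\|A(h_r)\|_*+\|(\p_0A)(h_r)\|_*\lesssim r^{-1/2}.
\end{equation}
By \eqref{poincare}, $\delta(A(h_r))=(\delta A)(h_r)+r\,(\p_0A)((yh)_r)$. Therefore
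\begin{equation}\label{av2}
\|\delta(A(h_r))\|_\#\lesssim r^{1/2}.
\end{equation}
The bounds \eqref{av1} and \eqref{av2} also hold for $B$.

Let $Y=B(f_r)$ and $Z=A(h_r)$, where $f,h$ are fixed and $1\le r\le|t|^{1/2}$. By \eqref{poincare},
\[
t\,\om(Y\al_{t,x}(\p_1Z))=\om\big(\delta(Y\al_{t,x}(Z))\big)-\om\big((\delta Y)\al_{t,x}(Z)\big)-\om\big(Y\al_{t,x}(\delta Z+x\p_0Z)\big).
\]
The first term on the right is $\lesssim|t|^{1/2}r^{-1}+1$, by \eqref{ext}, \eqref{prod1} and \eqref{av1}. The other terms are $\lesssim1+|x|r^{-1}$, by \eqref{av1} and \eqref{av2}. Hence
\begin{equation}\label{scale}
r\,\big|\om\big(B(f_r)\,\al_{t,x}(\p_1A(h_r))\big)\big|\lesssim\frac{|t|^{1/2}+|x|}{|t|}.
\end{equation}
By translation invariance, the derivative may equally be placed on $B$. For $r=1$ the same proof applies if $f$ or $h$ is the Dirac measure at $0$.

Now let $e:=\mathbf 1_{[0,1]}$ and $c_r:=\om(B(e_r)\al_{t,x}(A(e_r)))$, and let $c_0:=\om(B\al_{t,x}(A))$. The functions
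\[
h(y):=\int_{-\infty}^y(e-e_2)\qquad\text{and}\qquad k(y):=(1-y)e(y)
\]
are bounded and have compact support. Integration by parts gives
\[
A(e_r)-A(e_{2r})=-r\,\p_1A(h_r),\qquad A-A(e)=-\p_1A(k),
\]
and likewise for $B$. So $c_0-c_1$ and $c_r-c_{2r}$ are each a sum of two terms covered by \eqref{scale}.

Let $2^J\le|t|^{1/2}<2^{J+1}$. By \eqref{av1}, $|c_{2^J}|\lesssim2^{-J}\lesssim|t|^{-1/2}$. Adding the $J+1\lesssim\log|t|$ differences, we arrive at \eqref{ld}.
\end{proof}

\section{Proof of Theorems \ref{thm:rte} and \ref{thm:ld}}\label{sec:model}

We return to the model \eqref{H}. We prove the boost bound for the Gibbs states on large circles, where the energy density is an explicit operator on Fock space. The bound itself involves only the field $\phi$, so it passes to the infinite volume limit.

\subsection{Gibbs states on a circle}

Let $H_\ell=H_0+\int\wick{\cP_\ell(\vp)}dx$ be the Hamiltonian on the circle $\T_\ell$ of length $\ell$, as defined in the Supplement. Let
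\[
\om_\ell:=\Tr(\rho\,\cdot\,),\qquad \rho:=e^{-\beta H_\ell}/\Tr e^{-\beta H_\ell},\qquad\cD:=\bigcap_nD(H_\ell^n).
\]
We write $Y(t):=e^{itH_\ell}Ye^{-itH_\ell}$ and $\phi(u):=\int\vp(u(t,\cdot))(t)\,dt$. Since $\vp(g)$ is $H_\ell$-bounded and $i[H_\ell,\phi(u)]=-\phi(\p_tu)$, the operators $\phi(u)$ preserve $\cD$. A test function with compact support in $x$ is regarded as a function on $\R\times\T_\ell$ for large $\ell$. The next lemma is proved in Appendix \ref{sec:eucl}.

\begin{lemma}\label{lem:limit}
For Schwartz functions $u_j$ with compact support in $x$,
\[
\om_\ell(\phi(u_1)\cdots\phi(u_n))\to\om(\phi(u_1)\cdots\phi(u_n))\qquad(\ell\to\infty).
\]
The limit is a clustering thermal state in the sense of Sections \ref{sec:boost} and \ref{sec:second}. The associated $\cH,\Om,L,P$ are those of \eqref{LP}.
\end{lemma}

For real $F,f\in C^\infty(\T_\ell)$ we introduce the local energy and momentum,
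\begin{gather*}
H_0(F):=\frac12\int F\,\wick{\pi^2+(\p_x\vp)^2+m^2\vp^2}\,dx,\qquad
H(F):=H_0(F)+\int F\,\wick{\cP_\ell(\vp)}\,dx,\\
P(f):=-\int f\,\wick{\pi\,\p_x\vp}\,dx .
\end{gather*}
In Appendix \ref{sec:comm} we prove the following.

\begin{lemma}\label{lem:comm}
The operators $H(F)$ and $P(f)$ are symmetric on $\cD$, and bounded relative to a power of $H_\ell$. As quadratic forms on $\cD$,
\begin{equation}\label{cons}
i[H_\ell,H(F)]=P(F'),\qquad i[H(F),\vp(g)]=\pi(Fg).
\end{equation}
Moreover, uniformly in $\ell\ge1$ and in $F$,
\begin{equation}\label{double}
\om_\ell\big(i[P(F'),H(F)]\big)\lesssim\|F'\|_{H^2}^2 .
\end{equation}
\end{lemma}

\subsection{The boost bound}

\begin{proposition}\label{prop:bb}
The state $\om$ of the model \eqref{H} satisfies the boost bound.
\end{proposition}

\begin{proof}
Let $F(x)=x\chi(x/R)$, where $\chi\in C_0^\infty((-3,3))$ is real and equals $1$ on $[-2,2]$. Then $\|F'\|^2_{H^2}\lesssim R$. Let $\ell>6R$ and $K:=H(F)$. All commutators below are quadratic forms on $\cD$.

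We first show that $K$ generates boosts in $O_R$. Let $g$ be real and supported in $|x|\le R-|t|$, and let $|s|\le|t|$. Weyl operators $W$ with smooth test functions supported in $(-2R,2R)$ commute with $P(F'-1)$. Thus
\[
\lan P(F'-1)\psi,W\psi'\ran=\lan\psi,W\,P(F'-1)\psi'\ran,\qquad\psi,\psi'\in\cD .
\]
This relation is linear and weakly continuous in $W$. By (S2) it therefore holds for $W=\exp(i\varepsilon\vp(g)(s))$. We differentiate at $\varepsilon=0$, and use that $P(1)$ generates the translations. This gives
\[
i[P(F'),\vp(g)(s)]=i[P(1),\vp(g)(s)]=\vp(g')(s).
\]
By \eqref{cons}, $K=K(t)-\int_0^tP(F')(s)\,ds$ on $\cD$. Consequently
\[
i[K,\vp(g)(t)]=\pi(xg)(t)-t\,\vp(g')(t).
\]
By \eqref{cons} with $F=1$, $\pi(xg)(t)=\p_t\vp(xg)(t)$. Integrating over $t$, we find for $u$ supported in $O_R$ that
\[
i[K,\phi(u)]=-\phi(x\p_tu+t\p_xu)=\delta\phi(u).
\]
Since the $\phi(u)$ preserve $\cD$, it follows that $i[K,X]=\delta X$ for every polynomial $X$ in such fields.

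Next we apply Bogoliubov's inequality. Let $E_n$ be the eigenvalues of $H_\ell$, let $p_n$ be those of $\rho$, and take matrix elements in the eigenbasis. Then
\[
\om_\ell([K,X])=\sum_{n,n'}(p_n-p_{n'})K_{nn'}X_{n'n},\qquad
\om_\ell(X^*X+XX^*)=\sum_{n,n'}(p_n+p_{n'})|X_{n'n}|^2 ,
\]
and, by \eqref{cons},
\[
\om_\ell(i[P(F'),K])=\sum_{n,n'}(p_n-p_{n'})(E_{n'}-E_n)|K_{nn'}|^2 .
\]
The sums converge absolutely, because $K$, $P(F')$, $X$ and $X^*$ are bounded relative to a power of $H_\ell$. Using \eqref{tanh} with $y=\beta(E_{n'}-E_n)$, and then \eqref{double}, we obtain
\[
|\om_\ell(\delta X)|^2\le\frac\beta2\,\om_\ell(i[P(F'),K])\,\om_\ell(X^*X+XX^*)\le CR\,\om_\ell(X^*X+XX^*),
\]
with $C$ independent of $\ell$, $R$ and $X$.

By Lemma \ref{lem:limit} we may let $\ell\to\infty$. Finally, every element of $\fB$ supported in $O_R$ is a limit of polynomials in fields supported in $O_{2R}$. This gives \eqref{bb}.
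\end{proof}

\subsection{Conclusion}

Theorem \ref{thm:ld} follows from Lemma \ref{lem:limit}, Proposition \ref{prop:bb} and Theorem \ref{thm:rate}.

Clustering and the mean ergodic theorem give $\Hinv=\C\Om$. Hence, by Theorem \ref{thm:spec}, the spectrum of $L_v=L-vP$ on $\Om^\perp$ is purely absolutely continuous. By the Riemann--Lebesgue lemma, $e^{itL_v}$ converges weakly to the projection onto $\Om$. For $A\in\cM$ and $B'$ in the commutant $\cM'$, we thus have
\[
\lan B'\Om,\al_{t,vt}(A)B'\Om\ran=\lan B'^*B'\Om,e^{itL_v}A\Om\ran\to\|B'\Om\|^2\,\om(A).
\]
Since $\Om$ is separating for $\cM$, the vectors $B'\Om$ are dense in $\cH$. So \eqref{rte} holds for all vector states, and therefore for all normal states. This proves Theorem \ref{thm:rte}. \qed

\appendix

\section{Commutator estimates}\label{sec:comm}

Here we prove Lemma \ref{lem:comm}. Computations of this kind go back to \cite{GJ2,CJ}. What we need in addition is uniformity in $\ell$.

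\medskip

\noindent\textit{Domains.} Let $\Om_0$ be the Fock vacuum. For $k,q\in\frac{2\pi}\ell\mathbb Z$ set
\[
w_k:=\sqrt{k^2+m^2},\qquad \Theta(k,q):=\frac k{w_k}+\frac q{w_q},\qquad \hat f(k):=\int f(x)e^{-ikx}dx .
\]
Up to numerical factors, the coefficients of $a_k^*a_q^*$ in $P(f)$ and in $H_0(F)$ are
\begin{equation}\label{pair}
\ell^{-1}\hat f(k+q)\sqrt{w_kw_q}\,\Theta(k,q)\qquad\text{and}\qquad
\ell^{-1}\hat F(k+q)\frac{k+q}{w_k+w_q}\sqrt{w_kw_q}\,\Theta(k,q).
\end{equation}
The second formula uses the identity $(w_k+w_q)(w_kw_q+kq-m^2)=(k+q)(kw_q+qw_k)$.

We have $|\Theta|\le2$ everywhere, and $|\Theta|\lesssim|k+q|\,|k|^{-3}$ if $|k|\ge2|k+q|+1$. It follows that $\ell^{-1}\sum_{k+q=r}w_kw_q\Theta^2\lesssim\lan r\ran^3$. So the kernels \eqref{pair} are square summable, and
\begin{equation}\label{vac}
\|P(f)\Om_0\|^2\lesssim\|f\|_{H^2}^2\qquad\text{uniformly in }\ell\ge1 .
\end{equation}

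The number conserving parts of $P(f)$ and $H_0(F)$ are second quantizations of $w$-bounded operators. Integrated Wick polynomials in $\vp$ are bounded relative to a power of the number operator $N$. Hence, for fixed $\ell$, all our operators are bounded relative to $(H_0+1)(N+1)^n$ for some $n$. By (S1), they are bounded relative to a power of $H_\ell$.

The vectors with finitely many particles in finitely many modes form a core for $(H_0+1)(N+1)^n$. It is therefore enough to verify the commutator identities as forms on these vectors.

\medskip

\noindent\textit{Commutators.} Let $G$ be $H_0(F)$ or $P(f)$. The linear commutators are
\begin{align*}
i[H_0(F),\vp]&=F\pi,& i[H_0(F),\pi]&=\p_x(F\p_x\vp)-m^2F\vp,\\
i[P(f),\vp]&=-f\p_x\vp,& i[P(f),\pi]&=-\p_x(f\pi).
\end{align*}
By Wick's theorem, the commutator of $G$ with a Wick polynomial has two parts. The single contractions give the Wick ordering of the expression obtained from these relations by the Leibniz rule. The double contractions with a quadratic polynomial give the vacuum expectation of the commutator. The double contractions in $i[G,\wick{\cP_\ell(\vp(x))}]$ give
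\[
\tfrac12\,c_G(x,x)\,\wick{\cP_\ell''(\vp(x))},\qquad
c_G(x,y):=\lan\Om_0,i[G,\wick{\vp(x)\vp(y)}]\Om_0\ran .
\]

By the bounds on $\Theta$, these contractions are absolutely convergent sums, and $c_G$ is continuous. We may thus evaluate $c_G$ for $x\ne y$ and let $y\to x$. For $G=H_0(F)$ the result is $0$, since $\lan\Om_0,\pi(x)\vp(y)\Om_0\ran=0$ for $x\ne y$. For $G=P(f)$ we get
\[
c_G(x,y)=-(f(x)-f(y))\,S'(x-y),
\]
where $S(x):=\lan\Om_0,\vp(x)\vp(0)\Om_0\ran$. Since $xS'(x)\to-1/(2\pi)$ as $x\to0$, this gives $c_G(x,x)=f'(x)/(2\pi)$.

In $i[H_\ell,H(F)]$ there are therefore no double contractions; the vacuum expectation of $[H_0,H_0(F)]$ vanishes because $H_0\Om_0=0$. The two terms $\pm\int F\wick{\pi\cP_\ell'(\vp)}dx$ cancel, and what is left is $P(F')$. This proves the first identity in \eqref{cons}, and the second is immediate. In the same way,
\begin{equation}\label{PH}
\begin{split}
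i[P(f),H(F)]=\int\Big(&\tfrac12(F'f-Ff')\wick{\pi^2+(\p_x\vp)^2}+(Ff)'\wick{\tfrac12m^2\vp^2+\cP_\ell(\vp)}\\
&+\tfrac1{4\pi}Ff'\wick{\cP_\ell''(\vp)}\Big)dx+\lan\Om_0,i[P(f),H_0(F)]\Om_0\ran .
\end{split}
\end{equation}

\medskip

\noindent\textit{Proof of \eqref{double}.} Put $f=F'$ in \eqref{PH}. The state $\om_\ell$ is translation invariant, and $\int FF''=-\|F'\|_2^2$. Hence
\begin{equation}\label{PH2}
\om_\ell\big(i[P(F'),H(F)]\big)=\|F'\|_2^2\,\ell^{-1}\om_\ell(Q)+\lan\Om_0,i[P(F'),H_0(F)]\Om_0\ran ,
\end{equation}
where
\[
Q:=2H_0-\int\wick{m^2\vp^2+\tfrac1{4\pi}\cP_\ell''(\vp)}\,dx .
\]
We have $P(F')\Om_0=iH_0H_0(F)\Om_0$, and $H_0\ge2m$ on two-particle vectors. So the last term in \eqref{PH2} is at most $m^{-1}\|P(F')\Om_0\|^2$, which is controlled by \eqref{vac}.

It remains to show that $\om_\ell(Q)\lesssim\ell$. By the Peierls--Bogoliubov inequality,
\begin{equation}\label{PB}
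\tfrac\beta4\,\om_\ell(Q)\le\log\Tr e^{-\beta(H_\ell-Q/4)}-\log\Tr e^{-\beta H_\ell}.
\end{equation}
Up to an additive constant of order $\ell$, the operator $2(H_\ell-Q/4)$ is the Hamiltonian $\tilde H_\ell$ of the polynomial $2\cP+\frac12m^2\vp^2+\frac1{8\pi}\cP''$, which is bounded from below. By \eqref{nelson}, with $\beta/2$ in place of $\beta$,
\[
\Tr e^{-\beta\tilde H_\ell/2}\le\Tr e^{-\beta H_{0,\ell}/2}\ \Tr e^{-\ell\tilde H_{\beta/2}}\le e^{C\ell}\qquad(\ell\ge1).
\]
Also, $-\log\Tr e^{-\beta H_\ell}\le\beta\lan\Om_0,H_\ell\Om_0\ran\lesssim\ell$. Inserting these bounds into \eqref{PB} completes the proof. \qed

\section{Euclidean estimates}\label{sec:eucl}

Here we prove Lemma \ref{lem:limit}. The arguments are close to those of \cite{HK,GeJ,JR}. Let $\hat H$ be the Hamiltonian $H_\beta$ on the circle of length $\beta$, minus its lowest eigenvalue. By (S1), it has a spectral gap $\gamma>0$.

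\medskip

\noindent\textit{Moments.} The standard bound on annihilation operators and (S1) give
\[
|\lan\psi,\vp(f)\psi\ran|\lesssim\|f\|_{H^{-1}(\T_\beta)}\,\|\psi\|\,\|(\hat H+1)^{1/2}\psi\| .
\]
Hence $\hat H-\vp(f)\ge-C(\|f\|_{H^{-1}}+\|f\|_{H^{-1}}^2)$ for real $f$. Let $u$ be real, with spatial support in an interval of length at most $\ell-1$. The Feynman--Kac formula in the $x$ direction, (S3), gives
\begin{equation}\label{expm}
\int e^{\Phi(u)}d\mu_\ell\le\Tr e^{-\hat H}\,\exp\Big(C\int\big(\|u(\cdot,x)\|_{H^{-1}}+\|u(\cdot,x)\|_{H^{-1}}^2\big)dx\Big).
\end{equation}

The Dirac measure at $s$ belongs to $H^{-1}(\T_\beta)$ and depends continuously on $s$. So \eqref{expm} applies to the sharp-time fields $\Phi_s(g)$, and shows that they are approximated by smeared fields in every $L^p(\mu_\ell)$, uniformly in $\ell$. It also gives
\begin{equation}\label{mom}
\|\Phi_s(g)\|_{L^p(\mu_\ell)}\le Cp\,|g|,\qquad|g|:=\|g\|_1+\|g\|_2,\quad p\ge2 .
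\end{equation}
As $\ell\to\infty$, $e^{-\ell\hat H}$ converges in trace norm to the ground state projection. Therefore the moments of $\mu_\ell$ converge to those of the measure $\mu$ of (S4). The bounds \eqref{expm} and \eqref{mom} hold for $\mu$ as well.

\medskip

\noindent\textit{Real times.} For real $g_j\in C_0^\infty(\R)$, the function
\[
W_\ell(\zeta):=\om_\ell\big(\vp(g_1)(\zeta_1)\cdots\vp(g_n)(\zeta_n)\big)
\]
is holomorphic in the tube $\im\zeta_1<\dots<\im\zeta_n<\im\zeta_1+\beta$. Let $\sigma$ be the smallest of the $n$ gaps in this chain of inequalities, and let $p$ be the least even integer with $p\ge\beta/\sigma$.

Then $W_\ell(\zeta)$ is the trace of a product of unitary operators, of the operators $\rho^{1/2p}\vp(g_j)\rho^{1/2p}$, and of non-negative powers of $\rho$ with total exponent $1-n/p$. By (S3),
\[
\Tr\big(\rho^{1/2p}\vp(g)\rho^{1/2p}\big)^p=\int\prod_{k=1}^p\Phi_{k\beta/p}(g)\,d\mu_\ell\le\|\Phi_0(g)\|_{L^p(\mu_\ell)}^p .
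\]
H\"older's inequality for Schatten norms and \eqref{mom} now give
\begin{equation}\label{tube}
|W_\ell(\zeta)|\le(C/\sigma)^n\prod_j|g_j| .
\end{equation}

At purely imaginary points, $W_\ell$ is a moment of $\mu_\ell$, so it converges. By Vitali's theorem, $W_\ell$ converges locally uniformly in the tube to a function $W$ which obeys \eqref{tube}. By \eqref{tube}, the boundary values are tempered distributions with bounds uniform in $\ell$, and they converge too.

Positivity, translation invariance and the KMS condition pass to the limit. So does locality, which holds on the circle by (S2). By (S4), the limit is the Wightman functional of $\om$.

By \eqref{expm}, polynomials in the sharp-time fields are dense in the corresponding $L^2$ spaces. Hence the Euclidean monomials in (S4) give a total set in $\cH$. A vector orthogonal to $\fB\Om$ is orthogonal to this set, by analytic continuation. Thus $\fB\Om$ is dense in $\cH$.

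\medskip

\noindent\textit{Clustering.} Split $\{1,\dots,n\}$ into two non-empty sets $I$ and $J$. Suppose that the supports of the $g_j$, $j\in I$, lie to the left of those with $j\in J$, at a distance $\lambda\ge2$. Let $W_I$ and $W_J$ be the functions of the corresponding ordered subproducts, and put $\Delta:=W-W_IW_J$.

Let $b:=\beta/(4n)$, and consider the region $|\im\zeta_j-j\beta/n|\le b$, $j=1,\dots,n$. There $|\Delta|\le C\prod_j|g_j|$, by \eqref{tube}. At the purely imaginary points of this region, $\Delta$ is a covariance for the Markov process generated by $\hat H$. So there $|\Delta|\le Ce^{-\gamma\lambda}\prod_j|g_j|$.

We use the following fact. Let $f$ be holomorphic near the strip $|\im z|\le b$. Suppose that $|f|\le1$ on the strip, and that $|f|\le\eta<1$ on its intersection with the imaginary axis. Then
\[
\log|f(t+iy)|\le e^{-\pi|t|/2b}\cos(\pi y/2b)\,\log\eta ,
\]
by the Phragm\'en--Lindel\"of principle in each half-strip. Applying this to one variable at a time, we obtain
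\begin{equation}\label{clu}
|\Delta(\zeta)|\le C\exp\Big(-\gamma\lambda\,e^{-\frac\pi{2b}\sum_j|\re\zeta_j|}\Big)\prod_j|g_j|\qquad\text{if }\im\zeta_j=j\beta/n\text{ for all }j .
\end{equation}

Now smear in time with functions of the form \eqref{gauss}, and shift the contours to $\im\zeta_j=j\beta/n$. On the set $\sum_j|\re\zeta_j|\le(b/\pi)\log\lambda$, the right side of \eqref{clu} is $O(e^{-\gamma\sqrt\lambda})$. The complement of this set contributes $O(e^{-c\log^2\lambda})$, by the Gaussian decay of the test functions.

Thus expectations of products of translated elements of $\fG$ factorize across any spatial gap of length $\lambda$, up to $O(\lambda^{-\infty})$. A truncated function is a polynomial in such expectations, and it vanishes if they factorize exactly. Among $k$ points on a line there is a gap of at least $1/k$ times their diameter. Hence the truncated functions decay faster than any power of the diameter. In particular, $\om$ is clustering. \qed

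\section*{Supplement. Standard facts on the $\cP(\vp)_2$ model}

On the Fock space over $L^2(\T_\ell)$, $\ell>0$, let $\vp$ and $\pi$ be the time-zero fields of mass $m$, with $[\vp(f),\pi(g)]=i\int fg$. Let $H_0=H_{0,\ell}$ be the free Hamiltonian and $N$ the number operator.

On the circle, colons denote Wick ordering with respect to the Fock vacuum. The polynomial $\cP_\ell$ is chosen so that $\wick{\cP_\ell(\vp)}$ coincides with $\cP(\vp)$ Wick ordered as on the line. It has the same leading term as $\cP$, and its coefficients tend to those of $\cP$ as $\ell\to\infty$. The following facts hold for every real $\cP$ bounded from below.

\medskip

\noindent(S1) \textit{The Hamiltonian} \cite{GJ1,Ros,HK,Si}. The operator $H_\ell$ is self-adjoint and bounded from below, and $H_0\le2H_\ell+C_\ell$. Its lowest eigenvalue is simple, and $e^{-sH_\ell}$ is of trace class for $s>0$. For each $n$, the operator $(H_0+1)(N+1)^n$ is bounded relative to a power of $H_\ell$ (the higher order estimates). No uniformity in $\ell$ is required here.

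\medskip

\noindent(S2) \textit{Finite propagation speed} \cite{GJ1}. For an open interval $I$, let $\mathcal A(I)$ be the von Neumann algebra generated by the Weyl operators $e^{i(\vp(f)+\pi(g))}$ with real $f,g\in C_0^\infty(I)$. Then $e^{itH_\ell}\mathcal A(I)e^{-itH_\ell}\subset\mathcal A(I+[-|t|,|t|])$.

\medskip

\noindent(S3) \textit{Feynman--Kac formula and Nelson's symmetry} \cite{HK,GRS}. Let $\mu_\ell$ be the Euclidean $\cP(\vp)_2$ measure on $\T_\beta\times\T_\ell$. Denote its field by $\Phi$, and the sharp-time fields by $\Phi_s(g)$. For $s_1<\dots<s_n<s_1+\beta$,
\[
\om_\ell\big(\vp(g_1)(is_1)\cdots\vp(g_n)(is_n)\big)=\int\Phi_{s_1}(g_1)\cdots\Phi_{s_n}(g_n)\,d\mu_\ell .
\]
With $x$ regarded as the time, the same measure is the $\ell$-periodic path measure of $H_\beta$. Moreover,
\begin{equation}\label{nelson}
\frac{\Tr e^{-\beta H_\ell}}{\Tr e^{-\beta H_{0,\ell}}}=\frac{\Tr e^{-\ell H_\beta}}{\Tr e^{-\ell H_{0,\beta}}}. \tag{S}
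\end{equation}

\medskip

\noindent(S4) \textit{The thermal state} \cite{HK,KL,GeJ,JR}. Let $\mu$ be the law of the stationary ground state process of $H_\beta$, viewed as a random field on $\T_\beta\times\R$. The objects $\cH,\Om,\cM,L,P$ of the Introduction are obtained from $\mu$ by the Osterwalder--Schrader construction for periodic processes. In this construction, the square integrable functions of the fields $\Phi_s(g)$, $0\le s\le\beta/2$, are mapped contractively onto a dense subspace of $\cH$. For $0<s_1<\dots<s_n<\beta/2$, the monomial $\Phi_{s_1}(g_1)\cdots\Phi_{s_n}(g_n)$ is mapped to the analytic continuation of $\phi(t_1,g_1)\cdots\phi(t_n,g_n)\Om$ to $t_j=is_j$. The Wightman distributions of $\om$ are the boundary values of the analytically continued moments of $\mu$.

\end{document}
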